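\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Op}{\mathcal{O}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
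\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Real analytic Bonnet pairs of higher genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed orientable surface of sufficiently large genus admits two real analytic immersions into Euclidean $3$-space that induce the same metric and the same non-constant mean curvature, but are not congruent on any open set. The known compact Bonnet pairs are tori, built from isothermic surfaces with planar curvature lines. In place of that ansatz we use a Sym-type formula, which turns the loop group frame of a constant mean curvature surface in de Sitter space into a Bonnet pair. We solve the resulting period problem by the implicit function theorem, starting from an explicit meromorphic potential on the $4$-punctured sphere.
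\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
In 1867 Bonnet~\cite{Bonnet} asked to what extent a surface in $\R^3$ is determined by its metric and its mean curvature. Two immersions $f^\pm$ of an oriented surface form a \emph{Bonnet pair} if they induce the same metric and the same mean curvature function, while $f^-\neq A\circ f^+$ for every isometry $A$ of $\R^3$. Lawson and Tribuzy~\cite{LT} proved that there are no such pairs of spheres, and that at most two non-congruent immersions of a closed surface share a metric and a non-constant mean curvature. They left open whether compact pairs exist. Locally all pairs come from isothermic surfaces, by work of Bianchi and of Kamberov, Pedit and Pinkall~\cite{KPP}, so the global question is a period problem.

Planar and spherical curvature lines have been a principal tool for period problems of this kind since Abresch~\cite{Abresch} used them to describe the Wente tori. Cho, Pember and Szewieczek~\cite{CPS} studied this ansatz for Lie applicable surfaces, a class that contains the isothermic ones. They showed that such a surface with exactly one family of spherical curvature lines is swept out by a constrained elastic curve, and they raised the problem of closing these surfaces up. Isothermic tori with planar curvature lines then led Bobenko, Hoffmann and Sageman-Furnas~\cite{BHSF} to the first compact Bonnet pairs, which are real analytic tori.

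In genus $g\ge 2$ the Hopf differentials of a pair differ by a holomorphic quadratic differential with $4g-4$ zeros, and the surface has no foliation by curvature lines. Hoffmann, Payne, Sageman-Furnas and Szewieczek~\cite{HPSFS} record the existence of such pairs as unknown, even among smooth immersions, and propose an elliptic approach. They prove that a closed constant mean curvature (cmc) surface of positive genus in $\R^3$ yields a Bonnet pair exactly when its force and torque vanish around every cycle; see also~\cite{BCHP,BHPSF}. Cylinders with this property were found in~\cite{HSFS}, but no closed example is known.

We also start from cmc surfaces, and our tools come from their loop group theory. We use the method of Dorfmeister, Pedit and Wu~\cite{DPW}, with a real form of the kind studied in~\cite{DIK,BHS} for hyperbolic and Lorentzian space forms. Solving monodromy problems by the implicit function theorem in a Wiener algebra is due to Traizet~\cite{Traizet}. Heller, Heller and Traizet~\cite{HHT1,HHT2} showed how to use the reciprocal of the genus as the small parameter, for potentials on the $4$-punctured sphere. We follow their scheme with a different potential and different closing conditions.

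\subsection{Objectives}
Our goal is to solve the global Bonnet problem in all large genera, and to do so in the real analytic category.

\begin{maintheorem}
There is a $g_0$ such that for every $g\ge g_0$ the closed oriented surface of genus $g$ admits two real analytic immersions $f^\pm$ into $\R^3$ with the same metric and the same mean curvature function. The mean curvature is not constant, and $f^+$ and $f^-$ are not congruent on any non-empty open set. For even $g$, neither immersion factors through a non-trivial covering of a closed orientable surface.
\end{maintheorem}

The idea is to replace the cmc surfaces in $\R^3$ by cmc surfaces in de Sitter space. Then only half of the flux has to vanish, and the value of the mean curvature is an extra parameter. With enough symmetry there are as many parameters as conditions. Accordingly, we shall:
\begin{itemize}
\item give a formula for Bonnet pairs in terms of loop group frames, whose periods are read off from the monodromy;
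\item find potentials with two apparent singularities for which the period problem has a non-degenerate solution at infinite genus;
\item deform this solution and prove that it gives closed immersed surfaces.
\end{itemize}
The result has three limitations. The bound $g_0$ is not explicit. For odd $g$ we allow unbranched coverings of other examples. Finally, although the immersions are nowhere congruent, their images are mirror images of each other (Remark~\ref{rem:mirror}).

\subsection{Structure of the paper}
Section~\ref{sec:prelim} collects what we need about spinors and loop groups. In Section~\ref{sec:sym} we derive the formula for Bonnet pairs (Theorem~\ref{thm:sym}). The potentials are introduced in Section~\ref{sec:pot}, and their monodromy problem is solved in Section~\ref{sec:ift}. In Section~\ref{sec:closed} we show that the surfaces are immersed at the poles of the potential. This gives Theorem~\ref{thm:closed}, from which the Main Theorem follows.

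\section{Spinors and loop groups}\label{sec:prelim}

We write $X^\dagger$ for the conjugate transpose of a matrix and $\adj X$ for its adjugate, and we put
\[
J=\mat{1}{0}{0}{-1},\qquad \sigma=\mat{0}{1}{1}{0},\qquad \epsilon=\mat{0}{1}{-1}{0}.
\]

\subsection{Spinors}
Identify $\R^3$ with the traceless Hermitian $2\times2$ matrices, with inner product $(X,X')=\frac12\tr XX'$. For a column $\chi\in\C^2$ let $\chi^\flat=(-\chi_2,\chi_1)$ and $\chi^\perp=(\chi^\flat)^\dagger$. Then
\[
\chi^\flat\psi=\det(\chi,\psi),\qquad (X\chi)^\flat=\chi^\flat\adj X,\qquad (X\chi)^\perp=(\adj X)^\dagger\chi^\perp ,
\]
and $\det(\chi,\chi^\perp)=|\chi|^2$. The non-zero nilpotent matrices are the matrices $\chi\chi^\flat$ with $\chi\neq0$.

We recall the spinor representation (see for example~\cite{KS}). A map $f$ from a Riemann surface to $\R^3$ is a conformal immersion exactly when, locally, $f_z=\chi\chi^\flat$ with $\chi$ nowhere zero. Its metric is then $|\chi|^4|dz|^2$ and its oriented unit normal is $\mathfrak n=|\chi|^{-4}[f_{\bar z},f_z]$. Since $\mathfrak n\chi=-\chi$ and $\chi^\flat\mathfrak n=\chi^\flat$, we have $(\psi\chi^\flat+\chi\psi^\flat,\mathfrak n)=\det(\chi,\psi)$ for all $\psi$. The mean curvature and the Hopf differential $Q=(f_{zz},\mathfrak n)$ are therefore
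\begin{equation}\label{eq:HQ}
H=2|\chi|^{-4}\det(\chi,\chi_{\bar z}),\qquad Q=\det(\chi,\chi_z).
\end{equation}
The Codazzi equation is $Q_{\bar z}=\frac12|\chi|^4H_z$.

\subsection{Loop groups}
Let $\W$ be the Banach algebra of series $y=\sum_{k\in\mathbb Z}y_k\lambda^k$ with $\|y\|=\sum 2^{|k|}|y_k|<\infty$. These are holomorphic functions on $\frac12<|\lambda|<2$, and a prime denotes $\partial/\partial\lambda$. The subalgebra $\W^+$ consists of the series without negative powers. A bar conjugates the coefficients, and $\W_\R$, $\W^+_\R$ are the subalgebras with real coefficients. For scalars and for matrices define
\[
y^*(\lambda)=\overline{y(-1/\bar\lambda)},\qquad X^*(\lambda)=J\,X(-1/\bar\lambda)^\dagger J .
\]
In particular $\lambda^*=-\lambda^{-1}$, and
\begin{equation}\label{eq:star}
\mat{x}{u}{v}{-x}^{\!*}=\mat{x^*}{-v^*}{-u^*}{-x^*}.
\end{equation}
We shall use the groups
\[
\G=\SL(2,\W),\qquad \G^+=\SL(2,\W^+),\qquad \U=\{F\in\G:F^*F=I\},
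\]
and the set $\Op=\U\,\G^+$. If $\Phi=FB$ with $F\in\U$ and $B\in\G^+$, we call $F$ a \emph{unitary factor} of $\Phi$. Not every loop has one.

\begin{lemma}\label{lem:open}
The set $\Op$ is open in $\G$. Unitary factors are unique up to right multiplication by $\SU(1,1)$, and locally they can be chosen to depend real analytically on $\Phi\in\Op$.
\end{lemma}
\begin{proof}
The real Banach space $\fsl(2,\W)$ is the direct sum of $\fsl(2,\W^+)$ and the space of all $X-X^*$ with $X$ containing only negative powers. The latter exponentiates into $\U$. By the inverse function theorem, loops near $I$ factorise analytically. Near $F_0B_0\in\Op$, apply this to $F_0^{-1}\Phi B_0^{-1}$. If $F\in\U\cap\G^+$, then $F^{-1}=F^*$ contains neither negative nor positive powers, so $F\in\SU(1,1)$.
\end{proof}

The next lemma will keep our loops inside $\Op$. Let $\Sp\cong\SL(2,\C)$ be the subgroup of $\G$ formed by the loops
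\[
S=\mat{a}{b\lambda^{-1}}{c\lambda}{d},\qquad a,b,c,d\in\C,\quad ad-bc=1.
\]

\begin{lemma}\label{lem:sphere}
If the first column $v$ of $C\in\SL(2,\C)$ satisfies $v^\dagger Jv\neq0$, then $C\Sp\subset\Op$.
\end{lemma}
\begin{proof}
The elements of $\Sp$ with $d=\bar a$ and $c=-\bar b$ lie in $\U$, and the lower triangular ones lie in $\G^+$. So $\Sp\subset\Op$ by the Gram--Schmidt process. The same argument with $\lambda$ and $\lambda^{-1}$ interchanged gives $\epsilon\Sp\epsilon^{-1}\subset\Op$, and hence $\epsilon\Sp\subset\Op$.

By hypothesis $C=VT$ or $C=V\epsilon T$, with $V\in\SU(1,1)$ and $T$ upper triangular. It remains to see that $T\Sp\subset\Sp\G^+$. Diagonal matrices belong to $\Sp$. If $T$ is unipotent, then $S^{-1}TS-I$ is a constant multiple of $(d,-c\lambda)^{\mathsf T}(c\lambda,d)$, so $S^{-1}TS\in\G^+$.
\end{proof}

\begin{definition}\label{def:frame}
A \emph{frame} is a real analytic map $F$ from a Riemann surface to $\G$ such that
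\begin{equation}\label{eq:frame}
F^{-1}dF=\lambda^{-1}\Theta+\Omega+\lambda\Theta^*,
\end{equation}
where $\Theta$ and $\Omega=-\Omega^*$ are independent of $\lambda$, and $\Theta$ is a nowhere vanishing nilpotent $(1,0)$-form.

A holomorphic map $\Phi$ into $\G$ is \emph{admissible} if it takes values in $\Op$ and its \emph{potential} $\xi=\Phi^{-1}d\Phi$ has the form $\sum_{k\ge-1}\lambda^k\xi_k$ with $\xi_{-1}$ nowhere vanishing and nilpotent.
\end{definition}

Let $\Phi=FB$ be admissible. Then $F^{-1}dF=B\xi B^{-1}-dB\,B^{-1}$ contains no power of $\lambda$ below $-1$, its $\lambda^{-1}$-coefficient is conjugate to $\xi_{-1}$, and it changes sign under $*$. This is the basic observation of~\cite{DPW}:

\begin{lemma}\label{lem:dpw}
The local analytic unitary factors of an admissible map are frames.
\end{lemma}

Multiplying $\Phi$ on the right by a holomorphic map into $\G^+$ affects neither admissibility nor the unitary factors.

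\section{A Sym formula for Bonnet pairs}\label{sec:sym}

Fix $\mu\in(\frac12,2)$ and put $\kappa=\mu+\mu^{-1}$. Given a frame $F$, we define
\begin{equation}\label{eq:sym}
\begin{gathered}
Y=FJF^\dagger\big|_{\lambda=\mu},\qquad Z=\lambda F'F^{-1}\big|_{\lambda=\mu},\\
f^\pm=\kappa^{-1}(Y+Y^{-1})\pm i(Z^\dagger-Z).
\end{gathered}
\end{equation}
Here $Y$ is Hermitian with determinant $-1$ and $Z$ is traceless, so $f^\pm$ take values in $\R^3$. The derivative in $\lambda$ plays the same role as in the Sym--Bobenko formula~\cite{Bobenko}.

\begin{theorem}\label{thm:sym}
The maps $f^\pm$ are real analytic conformal immersions with the same metric and the same mean curvature. Their Hopf differentials are
\begin{equation}\label{eq:hopf}
Q^\pm=(\tr Y\pm i\kappa)\,q
\end{equation}
for a holomorphic quadratic differential $q\,dz^2$.
\end{theorem}
\begin{proof}
Let $\theta=F\Theta(\partial_z)F^{-1}$ and $\hat\theta=F\Theta^*(\partial_{\bar z})F^{-1}$, both evaluated at $\lambda=\mu$, so that $\hat\theta=Y\theta^\dagger Y^{-1}$. From~\eqref{eq:frame} we get
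\[
Y_z=\kappa\theta Y,\qquad Y_{\bar z}=\kappa\hat\theta Y,\qquad Z_z=-\mu^{-1}\theta,\qquad Z_{\bar z}=\mu\hat\theta .
\]
The $\lambda^{-1}$-coefficient of the Maurer--Cartan equation gives $\theta_{\bar z}=\mu[\hat\theta,\theta]$. Write locally $\theta=\psi\psi^\flat$ and let $r=\psi^\dagger Y^{-1}\psi$, a real function. Then
\[
\psi_{\bar z}=\mu\hat\theta\psi,\qquad \hat\theta\psi=rY\psi^\perp .
\]

Put $S_\pm=I\pm i\mu Y^{-1}$. These matrices are invertible because $Y$ is Hermitian, and $\adj S_\pm=I\mp i\mu Y$. Differentiating~\eqref{eq:sym}, we find
\[
f^\pm_z=\theta Y-Y^{-1}\theta\pm i\big(\mu^{-1}\theta+\mu Y^{-1}\theta Y\big)=\pm i\mu^{-1}S_\pm\,\theta\,\adj S_\pm .
\]
Thus $f^\pm_z=\chi_\pm\chi_\pm^\flat$ with $\chi_\pm=\mu^{-1/2}e^{\pm i\pi/4}S_\pm\psi\neq0$. So $f^\pm$ are conformal immersions. Their metrics agree, since $|S_\pm\psi|^2=|\psi|^2+\mu^2|Y^{-1}\psi|^2$.

Next, $(Y^{-1})_{\bar z}=-\kappa Y^{-1}\hat\theta$, and therefore
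\[
(S_\pm\psi)_{\bar z}=(\mu I\mp iY^{-1})\hat\theta\psi=\mp ir(I\pm i\mu Y)\psi^\perp=\mp ir\,(S_\pm\psi)^\perp .
\]
It follows that $(\chi_\pm)_{\bar z}=r\chi_\pm^\perp$ for both signs. By~\eqref{eq:HQ} both immersions have mean curvature $2r/|\chi_\pm|^2$.

Finally, $(Y^{-1})_z\psi=-\kappa Y^{-1}\theta\psi=0$ and $\det S_\pm=1+\mu^2\mp i\mu\tr Y$. Hence~\eqref{eq:HQ} gives~\eqref{eq:hopf} with $q=\det(\psi,\psi_z)$. The difference $Q^+-Q^-=2i\kappa q$ is holomorphic by the Codazzi equation.
\end{proof}

On a closed surface the two immersions are automatically non-congruent.

\begin{proposition}\label{prop:noncong}
Let $\Sigma$ be a closed connected Riemann surface of positive genus, covered by open sets carrying frames whose maps $Y$ and $f^\pm$ agree on overlaps. Then the mean curvature $H$ of $f^\pm$ is not constant, and $f^+$ and $f^-$ are not congruent on any non-empty open set.
\end{proposition}
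\begin{proof}
We have $q\not\equiv0$, since $\Sigma$ has no totally umbilic immersion. Suppose that $H$ is constant. Then $Q^+$ is holomorphic, so the real function $\tr Y$ is constant by~\eqref{eq:hopf}. Thus $0=(\tr Y)_z=\kappa\det(\psi,Y\psi)$, and $\psi$ is an eigenvector of $Y$ for one of its two distinct constant eigenvalues. As $Y_z\psi=\kappa\theta Y\psi=0$, the vector $\psi_z$ lies in the same eigenspace. This gives $q\equiv0$, a contradiction.

A congruence on an open set would give $(H,Q^-)=\pm(H,Q^+)$ there. Then $q$ or $H$ would vanish on that set, and so everywhere by analyticity. Both cases have been excluded.
\end{proof}

To control periods we introduce the subgroup
\[
\Gamma_\mu=\{M\in\G: M(\mu)\in\SU(2)\text{ and }M'(\mu)M(\mu)^{-1}\text{ is Hermitian}\}.
\]
If $F$ is replaced by $MF$ with $M\in\Gamma_\mu$ fixed, then $Y$ is conjugated by $M(\mu)$, while $Z$ is conjugated by $M(\mu)$ and shifted by a Hermitian matrix. The shift does not affect $Z^\dagger-Z$, and we obtain:

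\begin{lemma}\label{lem:period}
Left multiplication of $F$ by a fixed $M\in\Gamma_\mu$ conjugates $Y$ and $f^\pm$ by $M(\mu)$. Right multiplication by a map into $\SU(1,1)$ leaves them unchanged.
\end{lemma}

\begin{remark}
The following interpretation is not needed in the proofs. The map $Y$ takes values in de Sitter space $\{\det Y=-1\}$. Where $r\ne0$ it is a spacelike conformal immersion of constant mean curvature $\pm(\mu-\mu^{-1})/\kappa$. The periods of $Z$ represent its flux, and~\eqref{eq:sym} involves only their skew-Hermitian half. The factorised expression for $f^\pm_z$ is a counterpart of the formula of~\cite{KPP}.
\end{remark}

\section{A family of potentials}\label{sec:pot}

From now on $k_1\neq k_2$ are fixed coprime positive integers, and $\tau_j=1/k_j$. The real parameter $t$ is small; eventually it will be $1/(2n)$ for an integer $n$.

\subsection{The ansatz}
For angles $\varphi_1$ near $\pi/3$ and $\varphi_2$ near $2\pi/3$ put
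\[
p_j=e^{i\varphi_j},\qquad \Delta(w)=(w+w^{-1}-2\cos\varphi_1)(w+w^{-1}-2\cos\varphi_2).
\]
We call $p_1,p_2,\bar p_1,\bar p_2$ the \emph{ends}. Let $\V$ be the $8$-dimensional real vector space of $1$-forms
\begin{equation}\label{eq:eta}
\eta=\mat{\alpha}{\beta}{\gamma}{-\alpha}dw=\mat{\sA(w)}{\sB(w)}{-\sB(w^{-1})}{-\sA(w)}\frac{dw}{w\Delta(w)},
\end{equation}
where
\[
\sA(w)=\sA_0+\sA_1(w+w^{-1})+\sA_2(w^2+w^{-2}),\qquad \sB(w)=\sum_{k=-3}^{1}\sB_kw^k
\]
have real coefficients. These forms have at most simple poles at the ends, and their only other poles are at $0$ and $\infty$. With $d=2\cos\varphi_1+2\cos\varphi_2$, the expansions at $w=0$ are
\begin{align*}
\alpha&=\alpha_{-1}w^{-1}+\alpha_0+\cdots=\sA_2w^{-1}+(\sA_1+d\,\sA_2)+\cdots,\\
\beta&=\beta_{-2}w^{-2}+\beta_{-1}w^{-1}+\cdots=\sB_{-3}w^{-2}+(\sB_{-2}+d\,\sB_{-3})w^{-1}+\cdots,\\
\gamma&=\gamma_0+\gamma_1w+\cdots=-\sB_1-(\sB_0+d\,\sB_1)w+\cdots.
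\end{align*}
Hence $\alpha_{-1},\alpha_0,\beta_{-2},\beta_{-1},\gamma_0,\gamma_1,\sA_0,\sB_{-1}$ are linear coordinates on $\V$.

Our \emph{parameters} are
\[
\varphi_1,\varphi_2,s\in\R,\qquad h,\Lambda>0,\qquad a_1,a_2,a_3,\sA_0,\sB_{-1}\in\W^+_\R ,
\]
together with $\mu$. With $L=\lambda+t^2s$, they define $\eta\in\V\otimes\W^+_\R$ by
\begin{equation}\label{eq:param}
\begin{aligned}
\alpha_{-1}&=-t(s+La_1),&\beta_{-2}&=h(1+t^2a_1),&\gamma_0&=-h^{-1}L(s+La_1),\\
\alpha_0&=La_3+\tfrac12tha_2,&\beta_{-1}&=-2tha_3,&\gamma_1&=La_2 .
\end{aligned}
\end{equation}
We then let $\Phi$ be the multivalued solution of
\begin{equation}\label{eq:xi}
d\Phi=\Phi\xi,\quad \Phi(1)=I,\qquad \xi=\frac t\lambda\,C\eta C^{-1},\qquad C=\frac1{\sqrt{2i\Lambda}}\mat{\Lambda}{\Lambda}{-i}{i}.
\end{equation}

Put $\iota(w)=1/w$ and $\rho(w)=1/\bar w$. The pullback of $\eta$ by $\iota$ is $\sigma\eta\sigma$. Moreover $C\sigma=JC$, and $\bar C$ is a scalar multiple of $C\sigma$. Consequently, as germs at $w=1$,
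\begin{equation}\label{eq:symm}
\Phi\circ\iota=J\Phi J,\qquad \Phi\circ\rho=\bar\Phi .
\end{equation}
For the same reason the residue $R_j$ of $C\eta C^{-1}$ at $p_j$ lies in $\fsl(2,\W^+_\R)$, and the residue at $\bar p_j$ is $JR_jJ$.

\subsection{The singularities}
The purpose of~\eqref{eq:param} is to make the poles at $0$ and $\infty$ apparent. Poles of potentials at smooth points of cmc surfaces were analysed in~\cite{DH}.

\begin{lemma}\label{lem:apparent}
Let $t\neq0$, and put
\[
K=\frac L{th},\qquad G=\mat{w^{-1}}{0}{K}{w}.
\]
Then $\Phi CG$ extends holomorphically across $w=0$. In particular $\Phi$ has no monodromy about $0$ or $\infty$.
\end{lemma}
\begin{proof}
The potential of $\Phi CG$ is
\begin{equation}\label{eq:gauged}
\begin{split}
&\frac t\lambda\mat{\alpha+Kw\beta}{w^2\beta}{w^{-2}\gamma-2Kw^{-1}\alpha-K^2\beta}{-\alpha-Kw\beta}dw\\
&\qquad+\mat{-w^{-1}}{0}{Kw^{-2}}{w^{-1}}dw .
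\end{split}
\end{equation}
It is holomorphic at $w=0$ if and only if
\[
\alpha_{-1}+K\beta_{-2}=\lambda/t,\qquad \gamma_0=K\alpha_{-1},\qquad \gamma_1=2K\alpha_0+K^2\beta_{-1}.
\]
These three identities follow from~\eqref{eq:param}. The point $\infty$ is dealt with by~\eqref{eq:symm}.
\end{proof}

Write $\eta^0$ for the value of $\eta$ at $\lambda=0$, and let
\[
\sD(w)=\big(\sA(w)^2-\sB(w)\sB(w^{-1})\big)\big|_{\lambda=0}.
\]
Then $\det\eta^0=-\sD\,(w\Delta)^{-2}dw^2$. For $t\neq0$ the $\lambda^{-1}$-coefficient of~\eqref{eq:gauged} is conjugate to $t\eta^0$, so $\det\eta^0$ is holomorphic at $w=0$. By continuity this also holds for $t=0$. Therefore
\begin{equation}\label{eq:D}
\sD(w)=\sD_0+\sD_1(w+w^{-1})+\sD_2(w^2+w^{-2}),
\end{equation}
and nilpotency of $\eta^0$ amounts to three real equations.

At the ends we use the method of Frobenius. Fix $\delta=1/10$ and put $\hat N_j=R_j/(\lambda\tau_j)$. All estimates below are locally uniform in the parameters.

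\begin{lemma}\label{lem:frob}
For small $t$, the branch of $\Phi$ obtained along a fixed path has, for $0<|w-p_j|\le\delta$, the form
\[
\Phi=\Phi_j\,(w-p_j)^{t\tau_j\hat N_j}P_j(w).
\]
Here $\Phi_j=I+O(t)$ is independent of $w$, and $P_j=I+O(t|w-p_j|)$ is holomorphic on the whole disc.
\end{lemma}
\begin{proof}
With $z=w-p_j$ write $\xi=t\tau_j\hat N_j\,dz/z+t\sum_{k\ge0}X_kz^k\,dz$. The Taylor coefficients $Y_k$ of $P_j$ must satisfy $Y_0=I$ and
\[
(k+t\tau_j\ad\hat N_j)Y_k=t\sum_{l<k}Y_lX_{k-1-l}.
\]
For small $t$ and all $k\ge1$ the operator on the left has an inverse of norm at most $2$. So this is a fixed point problem with contraction constant $O(t)$ in the norm $\sum\|Y_k\|\delta^k$. The estimate for $\Phi_j$ follows by evaluating at a point with $|z|=\delta$.
\end{proof}

\subsection{The monodromy}
Let $c_j$ be the loop that starts at $1$, follows the unit circle anticlockwise towards $p_j$, encircles $p_j$ positively and returns the same way. The loop $c_2$ bypasses $p_1$ inside the unit disc. Continuation along $c_j$ takes $\Phi$ to $M_j\Phi$, and the loop $c_1c_2$ has monodromy $M_1M_2$. By~\eqref{eq:symm} and Lemma~\ref{lem:apparent}, the monodromy group of $\Phi$ is generated by
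\[
M_1,\quad M_2,\quad JM_1J,\quad JM_2J .
\]
Since $M_j=I+2\pi it\tau_j\hat N_j+O(t^2)$, taking logarithms defines $N_1,N_2\in\fsl(2,\W)$ such that
\begin{equation}\label{eq:N}
M_1=E_1^2,\quad M_2=E_1^{-1}E_2^2E_1,\qquad E_j=\exp(\pi it\tau_jN_j).
\end{equation}
They depend analytically on $t$ and the parameters, and $N_j=\hat N_j$ at $t=0$. We write
\[
N_j=\mat{x_j}{u_j}{v_j}{-x_j}.
\]

\begin{lemma}\label{lem:N}
The entries of $N_j$ lie in $\W_\R$. If $t\neq0$ and $\det R_j=-\tau_j^2\lambda^2$ for $j=1,2$, then $N_j^2=I$ and
\begin{equation}\label{eq:rel}
x_2=x_1\big(\kappa_1+\kappa_2\tr N_1N_2\big),
\end{equation}
where $\kappa_1=-\sin(2\pi t\tau_1)\cot(2\pi t\tau_2)$ and $\kappa_2=\sin^2(\pi t\tau_1)$.
\end{lemma}
\begin{proof}
The reflection $\rho$ takes $c_1$ to $c_1^{-1}$ and $c_2$ to $c_1c_2^{-1}c_1^{-1}$. By~\eqref{eq:symm} we get $\bar M_1=M_1^{-1}$ and $\bar M_2=M_1M_2^{-1}M_1^{-1}$. Hence $\bar E_1=E_1^{-1}$ and $\bar E_2^2=E_2^{-2}$, which gives $\bar N_j=N_j$.

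By Lemma~\ref{lem:frob}, $N_j$ is conjugate to $\hat N_j$, and the hypothesis says that $\hat N_j^2=I$.

Let $c$ be a path from $1$ to $-1$ in the upper half-plane, outside the unit disc, and let $T$ be the value of $\Phi$ at its end. The path $\iota c$ lies in the unit disc, and the corresponding value is $JTJ$. On the sphere minus the ends, $c_1c_2$ is homotopic to $c\,(\iota c)^{-1}$. Thus $M_1M_2=TJT^{-1}J$, and so
\[
0=\tr(M_1M_2J)=\tr(E_1JE_1\,E_2^2).
\]
Using $N_1^2=I$ and $N_1J+JN_1=2x_1I$, we find
\begin{align*}
E_1JE_1&=J+i\sin(2\pi t\tau_1)\,x_1I-2\kappa_2x_1N_1,\\
E_2^2&=\cos(2\pi t\tau_2)I+i\sin(2\pi t\tau_2)N_2 .
\end{align*}
Taking the trace of the product gives~\eqref{eq:rel}.
\end{proof}

\section{The monodromy problem}\label{sec:ift}

\subsection{The equations}
We want the monodromy to lie in $\U$, to be finite at $\lambda=\mu$, and to be conjugate into $\Gamma_\mu$. To this end we impose, for $j=1,2$,
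\begin{gather}
\sD_0=\sD_1=\sD_2=0,\label{eq:I}\\
\lambda^{-1}\big(\det R_j-\det R_j|_{\lambda=0}\big)+\tau_j^2\lambda=0,\label{eq:II}\\
u_1u_1^*-x_1x_1^*+1=0,\qquad v_2v_2^*-x_2x_2^*+1=0,\label{eq:III}\\
x_1-x_1^*=0,\qquad x_1(\mu)=0,\qquad x_1'(\mu)=0,\label{eq:IV}\\
u_1(\mu)-u_2(\mu)=0.\label{eq:V}
\end{gather}
Let $\W^{\mathrm s}$ and $\W^{\mathrm a}$ be the subspaces of $\W_\R$ on which $y^*=y$ and $y^*=-y$, respectively. By Lemma~\ref{lem:N}, the left-hand sides form an analytic map of $t$ and the parameters into the real Banach space
\[
\R^3\times(\W^+_\R)^2\times(\W^{\mathrm s})^2\times(\W^{\mathrm a}\times\R^2)\times\R .
\]
Note that~\eqref{eq:I} and~\eqref{eq:II} together imply $\det R_j=-\tau_j^2\lambda^2$.

\subsection{The solution}
We first examine the case $t=0$. Then~\eqref{eq:param} gives $\alpha_{-1}=\beta_{-1}=0$ and $\beta_{-2}=h$, while $\alpha_0,\gamma_0,\gamma_1$ are arbitrary elements of $\lambda\W^+_\R$. Write $\eta=\eta^0+\lambda\eta^1$. The form $\eta^0$ has
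\[
\sA=\sA_0(0),\qquad \sB=hw^{-3}-h\,d\,w^{-2}+\sB_{-1}(0)w^{-1}.
\]
The form $\eta^1$ is an arbitrary element of $\V_0\otimes\W^+_\R$, where $\V_0\subset\V$ is the $5$-dimensional subspace of forms that are holomorphic at $0$. We may therefore use
\[
\varphi_1,\ \varphi_2,\ h,\ \Lambda,\ \sA_0(0),\ \sB_{-1}(0),\ \eta^1,\ \mu
\]
as coordinates on the parameter space. Taking the residues of $C(\,\cdot\,)C^{-1}$ at $p_1$ and $p_2$ identifies $\V_0$ with the pairs in $\fsl(2,\R)^2$ whose sum has zero diagonal. Indeed, this map is injective, the constraint is the residue theorem, and the dimensions agree.

At $t=0$, with all coefficients evaluated at $\lambda=0$,
\[
\sD_0=\sA_0^2-h^2(1+d^2)-\sB_{-1}^2,\qquad \sD_1=hd(h+\sB_{-1}),\qquad \sD_2=-h\sB_{-1}.
\]
This map is a submersion along the submanifold
\[
\mathcal M=\{\sA_0(0)=h,\ \ \sB_{-1}(0)=0,\ \ \varphi_2=\pi-\varphi_1\},
\]
which is locally its zero set. On $\mathcal M$ we have
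\[
\eta^0=h\mat{1}{w^{-3}}{-w^3}{-1}\frac{dw}{w(w^2+w^{-2}-2\cos2\varphi_1)},
\]
and taking residues gives
\begin{equation}\label{eq:res}
R_j|_{\lambda=0}=\frac h{4\sin2\varphi_j}\mat{-\sin3\varphi_j}{\Lambda(1-\cos3\varphi_j)}{-\Lambda^{-1}(1+\cos3\varphi_j)}{\sin3\varphi_j}.
\end{equation}

We define the \emph{central value} to be the point of $\mathcal M$ with
\begin{equation}\label{eq:central}
\varphi_1=\frac\pi3,\qquad h=\sqrt{3\tau_1\tau_2},\qquad \Lambda=\sqrt{\tau_1/\tau_2},\qquad \mu=1,
\end{equation}
and with $\eta^1$ chosen so that
\begin{equation}\label{eq:Ncentral}
\hat N_1=\mat{0}{\lambda^{-1}}{\lambda}{0},\qquad \hat N_2=\mat{0}{\lambda}{\lambda^{-1}}{0}.
\end{equation}
This choice is possible by~\eqref{eq:res} and our description of $\V_0$. The central value satisfies \eqref{eq:I}--\eqref{eq:V} at $t=0$.

\begin{proposition}\label{prop:ift}
For small $|t|$, the system \eqref{eq:I}--\eqref{eq:V} has a solution that depends analytically on $t$ and equals the central value at $t=0$.
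\end{proposition}
\begin{proof}
By the implicit function theorem, it suffices to show that at $t=0$ the derivative of \eqref{eq:II}--\eqref{eq:V} along $\mathcal M$ is invertible at the central value. On $\mathcal M$ write
\[
R_1=\tau_1\mat{X}{S_1}{T_1}{-X},\qquad R_2=\mat{-\tau_1X}{\tau_2T_2}{\tau_2S_2}{\tau_1X}.
\]
The central value has $X=0$, $S_j=1$ and $T_j=\lambda^2$.

The map $(\varphi_1,h,\Lambda)\mapsto(X(0),S_1(0),S_2(0))$ is a local diffeomorphism there. Indeed, by~\eqref{eq:res}, $X(0)$ has a simple zero along $\varphi_1=\pi/3$, and on that hypersurface
\[
S_1(0)=\frac{h\Lambda}{\sqrt3\,\tau_1},\qquad S_2(0)=\frac h{\sqrt3\,\Lambda\tau_2}.
\]
The coefficients of positive powers of $\lambda$ in $X$, $S_j$, $T_j$ are coordinates for $\eta^1$. Since $R_j|_{\lambda=0}$ is nilpotent, $T_j(0)=O(X(0)^2)$. So the tangent space of $\mathcal M$ consists of all variations
\[
\dot X,\dot S_1,\dot S_2\in\W^+_\R,\qquad \dot T_1,\dot T_2\in\lambda\W^+_\R,\qquad \dot\mu\in\R .
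\]

At $t=0$ we have $x_1=X/\lambda$, $u_1=S_1/\lambda$, $v_2=S_2/\lambda$ and $u_2=T_2/\lambda$. The linearised system is triangular.
\begin{enumerate}
\item The equations~\eqref{eq:III} linearise to $-(\dot S_j+\dot S_j^*)$. This is an isomorphism from $\W^+_\R$ to $\W^{\mathrm s}$.
\item The equations~\eqref{eq:II} linearise to $-\tau_j^2\lambda^{-1}(\dot T_j+\lambda^2\dot S_j)$. As a function of $\dot T_j$ this is an isomorphism from $\lambda\W^+_\R$ to $\W^+_\R$.
\item With $y=\dot X/\lambda$, the equations~\eqref{eq:IV} linearise to $(y-y^*,\,y(1),\,y'(1))$. The first component maps $\lambda^{-1}\W^+_\R$ onto $\W^{\mathrm a}$, with kernel spanned by $1$ and $\lambda^{-1}-\lambda$. The other two components send these to $(1,0)$ and $(0,-2)$. So this map is an isomorphism too.
\item The equation~\eqref{eq:V} linearises to $\dot S_1(1)-\dot T_2(1)-2\dot\mu$.
\end{enumerate}
Hence the derivative is invertible.
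\end{proof}

\subsection{Consequences}
From now on the parameters are those of Proposition~\ref{prop:ift}, and $t>0$ is small. The number $u=u_1(\mu)$ is close to $1$, and we put $\Pi=\diag(u^{-1/2},u^{1/2})$.

\begin{proposition}\label{prop:mon}
Every monodromy $M$ of $\Phi$ satisfies $M\in\U$ and $\Pi M\Pi^{-1}\in\Gamma_\mu$. Moreover
\begin{equation}\label{eq:atmu}
\Pi M_j(\mu)\Pi^{-1}=\exp(2\pi it\tau_j\sigma),\qquad j=1,2 .
\end{equation}
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:N} we have $x_j^2+u_jv_j=1$. The functions $u_1$ and $v_2$ are close to $\lambda^{-1}$, so they are units of $\W$. From $x_1=x_1^*$ and~\eqref{eq:III} we get $u_1(u_1^*+v_1)=0$. Thus $N_1^*=N_1$ by~\eqref{eq:star}.

Let $e=x_2-x_2^*$. The second equation in~\eqref{eq:III} gives $v_2(u_2+v_2^*)=-x_2e$, and therefore $\|N_2-N_2^*\|=O(\|e\|)$. On the other hand, subtracting from~\eqref{eq:rel} its image under $*$ yields
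\[
e=\kappa_2x_1\tr\big(N_1(N_2-N_2^*)\big).
\]
As $\kappa_2=O(t^2)$, we conclude that $e=0$ and $N_2^*=N_2$. Hence $E_1,E_2\in\U$.

By~\eqref{eq:IV} and~\eqref{eq:rel}, both $x_1$ and $x_2$ vanish at $\mu$ together with their first derivatives. With~\eqref{eq:V} this gives $\Pi N_j(\mu)\Pi^{-1}=\sigma$, and~\eqref{eq:atmu} follows. It also gives $(u_jv_j)'(\mu)=0$, so that
\[
N_j'(\mu)=[X_j,N_j(\mu)],\qquad X_j=\frac{u_j'(\mu)}{2u}\,J .
\]
The matrix $X_j$ is real and diagonal. For $E=\Pi E_j\Pi^{-1}$ we therefore have $E(\mu)\in\SU(2)$, and
\[
E'(\mu)E(\mu)^{-1}=X_j-E(\mu)X_jE(\mu)^{-1}
\]
is Hermitian. So $\Pi E_j\Pi^{-1}\in\Gamma_\mu$.

The groups $\U$ and $\Gamma_\mu$ are invariant under conjugation by $J$, which commutes with $\Pi$. The claim now follows from~\eqref{eq:N}.
\end{proof}

\section{Closed Bonnet pairs}\label{sec:closed}

Let $n$ be a large integer, and put
\[
t=\frac1{2n},\qquad m_j=nk_j,\qquad \ell=nk_1k_2 ,
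\]
so that $t\tau_j=1/(2m_j)$. By~\eqref{eq:atmu}, the monodromy at $\lambda=\mu$, taken modulo $\pm I$, is a cyclic group of order $\ell$. The loops about $p_j$ and $\bar p_j$ have order $m_j$ in it. Let $\Sigma$ be the corresponding connected cyclic covering of the sphere, branched over the four ends. By the Riemann--Hurwitz formula its genus is
\begin{equation}\label{eq:genus}
g=1+\ell-\frac\ell{m_1}-\frac\ell{m_2}=nk_1k_2-k_1-k_2+1 .
\end{equation}

\subsection{Regularity}
Let $\Sigma^\circ$ be obtained from $\Sigma$ by removing the points over $0$, $\infty$ and the ends. It remains to show that $\Phi$ has a unitary factor on all of $\Sigma^\circ$, and that the frames extend over the removed points. This is where we use $k_1\neq k_2$.

\begin{proposition}\label{prop:regular}
For large $n$, every branch of $\Phi$ is admissible on $\Sigma^\circ$. Near each point of $\Sigma\setminus\Sigma^\circ$ there is a holomorphic map $G$ from a punctured neighbourhood to $\G^+$, defined up to sign, such that $\Phi G$ extends to an admissible map across that point.
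\end{proposition}
\begin{proof}
All limits are taken as $n\to\infty$, so the parameters tend to the central value. The monodromy lies in $\U$, and thus it suffices to treat one branch at each point. Since $iJ\in\U\cap\G^+$, the set $\Op$ is invariant under conjugation by $J$. By~\eqref{eq:symm} the points $\infty$ and $\bar p_j$ then need no separate treatment. We shall use repeatedly that a compact subset of the open set $\Op$ has a uniform neighbourhood contained in $\Op$.

\emph{The leading coefficient.} The form $\xi_{-1}=tC\eta^0C^{-1}$ is nilpotent by~\eqref{eq:I}. At $\lambda=0$, the polynomial $w^3\sB(w)$ converges to a positive constant, uniformly on $|w|\le1$. By~\eqref{eq:eta}, $\xi_{-1}$ vanishes nowhere on $\Sigma^\circ$.

\emph{Away from the poles.} Remove the discs of radius $\delta$ about $0$, $p_1$, $p_2$ and their images under $\iota$. On the rest of the sphere $\xi=O(t)$. So the branches of $\Phi$ reached along paths of bounded length converge uniformly to $I$, and they lie in $\Op$.

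\emph{Near $w=0$.} With $K$ and $G$ as in Lemma~\ref{lem:apparent}, the map $\Psi=\Phi CG$ is holomorphic on $|w|\le\delta$, and $CG\in\G^+$ for $w\neq0$. The $\lambda^{-1}$-coefficient of its potential~\eqref{eq:gauged} is nilpotent. It is non-zero at $w=0$ because $\beta_{-2}(0)\ne0$.

For large $n$ the function $L$ is a unit of $\W$, with $L^{-1}\to\lambda^{-1}$. Thus $K^{-1}\to0$. From the factorisation
\[
G=\mat{1}{(Kw)^{-1}}{0}{1}\mat{0}{-K^{-1}}{K}{w}
\]
we see that
\[
P=\Phi C\mat{1}{(Kw)^{-1}}{0}{1}
\]
is holomorphic on $|w|\le\delta$. On the boundary circle $P$ converges uniformly to the central value $C_0$ of $C$. By the maximum principle it does so on the whole disc.

Put $\zeta=w/(th)$, so that $Kw=L\zeta$. Then
\begin{align*}
\Phi C&=P\mat{1}{-(L\zeta)^{-1}}{0}{1}&&\text{for }|\zeta|\ge1,\\
\Psi&=P\mat{0}{-L^{-1}}{L}{\zeta}\mat{(th)^{-1}}{0}{0}{th}&&\text{for }|\zeta|\le1 .
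\end{align*}
Hence, up to a right factor in $\G^+$, the values of $\Psi$ approach a fixed compact subset of $C_0\Sp$, uniformly on $|w|\le\delta$. The first column of $C_0$ is a multiple of $(\Lambda,-i)^{\mathsf T}$ with $\Lambda^2=k_2/k_1\neq1$. So $C_0\Sp\subset\Op$ by Lemma~\ref{lem:sphere}, and $\Psi$ is admissible.

\emph{Near the end $p_j$.} The function $\zeta=(w-p_j)^{1/m_j}$ is a local coordinate on $\Sigma$, and $|\zeta|<1$ over the disc $|w-p_j|\le\delta$. Let $e=(0,1)^{\mathsf T}$ if $j=1$, and $e=(1,0)^{\mathsf T}$ if $j=2$. The vector $v=\lambda(I+\hat N_j)e$ has entries in $\W^+$ and satisfies $\hat N_jv=v$. By~\eqref{eq:Ncentral}, $\det(v,e)$ converges to $\pm1$, so $\nu=1/\det(v,e)$ is a unit of $\W^+$. The matrix $V$ with columns $v$ and $\nu e$ lies in $\G^+$, and
\[
V^{-1}\hat N_jV=\mat{1}{\nu\lambda^{-1}}{0}{-1}.
\]
Now let $G=V\diag(\zeta^{-1/2},\zeta^{1/2})$. Since $(w-p_j)^{t\tau_j\hat N_j}=\zeta^{\hat N_j/2}$, Lemma~\ref{lem:frob} gives
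\begin{equation}\label{eq:end}
\Phi G=\Phi_j\,V\mat{1}{\frac12\nu\lambda^{-1}(\zeta-1)}{0}{1}\,G^{-1}P_jG .
\end{equation}
The last factor is single-valued and holomorphic in $\zeta$, and it equals $I+O(t|\zeta|^{m_j-1})$. So $\Phi G$ extends holomorphically to $\zeta=0$. Its potential has the form required in Definition~\ref{def:frame} for $\zeta\neq0$, and at $\zeta=0$ it equals
\[
\mat{0}{\frac12\nu\lambda^{-1}}{0}{0}d\zeta ,
\]
which has that form as well.

Finally, $\Phi_j\to I$ and $\nu\to\pm1$, while $V$ converges to
\[
\mat{1}{0}{\lambda}{1}\quad\text{if }j=1,\qquad \epsilon^{-1}\mat{1}{0}{-\lambda}{1}\quad\text{if }j=2 .
\]
Hence the values of~\eqref{eq:end} uniformly approach a fixed compact subset of $\Sp$ or of $\epsilon^{-1}\Sp$. Both sets lie in $\Op$ by Lemma~\ref{lem:sphere}, and so $\Phi G$ is admissible.
\end{proof}

\subsection{The main result}
By the \emph{order} of an umbilic we mean the vanishing order of the Hopf differential.

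\begin{theorem}\label{thm:closed}
Let $k_1\neq k_2$ be coprime positive integers. For all sufficiently large $n$ there is a real analytic Bonnet pair $f^\pm\colon\Sigma\to\R^3$ on a closed surface of genus $nk_1k_2-k_1-k_2+1$. Its mean curvature is not constant, and $f^+$ and $f^-$ are not congruent on any non-empty open set. Each immersion has $2k_2$ umbilics of order $nk_1-2$, has $2k_1$ umbilics of order $nk_2-2$, and has no others.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:regular} and Lemma~\ref{lem:dpw}, every point of $\Sigma$ has a neighbourhood carrying a frame $F$ which, on $\Sigma^\circ$, is a unitary factor of a branch of $\Phi$. Then $\Pi F$ is a frame too, and we apply~\eqref{eq:sym} to it.

Two branches of $\Phi$ at a point of $\Sigma^\circ$ differ by a monodromy $M$, which satisfies $M(\mu)=\pm I$ by the definition of $\Sigma$. By Proposition~\ref{prop:mon} and Lemma~\ref{lem:open}, the corresponding frames differ by $\Pi M\Pi^{-1}\in\Gamma_\mu$ on the left and by a map into $\SU(1,1)$ on the right. Lemma~\ref{lem:period} shows that $Y$ and $f^\pm$ are well defined on $\Sigma^\circ$, and hence on $\Sigma$. Theorem~\ref{thm:sym}, Proposition~\ref{prop:noncong} and~\eqref{eq:genus} now give everything except the statement about umbilics.

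By~\eqref{eq:hopf} the umbilics are the zeros of $q\,dz^2\not\equiv0$, with the same orders. The deck transformations of $\Sigma$ act on $f^\pm$ by rotations, again by Lemma~\ref{lem:period}. So $q\,dz^2$ descends to the sphere, with at most simple poles at the four ends. It is therefore a non-zero multiple of $dw^2/(w^2\Delta)$. Its zeros on $\Sigma$ are the $2\ell/m_j$ points over $p_j$ and $\bar p_j$, each of order $m_j-2$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
The choice $(k_1,k_2)=(1,2)$ gives $g=2n-2$, and so all large even genera. Suppose that one of these immersions factors through a covering of a closed orientable surface. The degree of the covering divides the number of umbilics of order $2n-2$, which is $2$. It also divides $g-1$, which is odd. So the degree is $1$.

The choice $(k_1,k_2)=(1,3)$ gives $g=3n-3$. Together, the two families realise as $g-1$ every large integer that is odd or congruent to $2$ modulo $3$. Every sufficiently large integer has a divisor of this kind: either its odd part is large, or it is divisible by a large odd power of $2$. A closed surface of positive genus has connected unbranched coverings of every degree, and such a covering multiplies $g-1$ by its degree. Pulling back our pairs gives all remaining large genera.
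\end{proof}

\begin{remark}\label{rem:mirror}
By~\eqref{eq:symm}, the reflection $\rho$ lifts to $\Sigma$ so that $Y\circ\rho=\bar Y$ and $f^\pm\circ\rho=\overline{f^\mp}$. Complex conjugation is a reflection of $\R^3$, so the two images are mirror images. In other words, $\rho$ is an intrinsic isometry of $f^+$ that preserves the mean curvature but is not induced, even locally, by an isometry of $\R^3$.
\end{remark}

\begin{remark}
The proof of Proposition~\ref{prop:regular} suggests an informal picture. For large $n$, each immersion looks like $k_1+k_2$ copies of a round sphere, joined along the equator by $\ell$ periods of a small minimal surface whose Gauss map has degree three. A further $2\ell$ spheres are attached at the flat ends $w=0,\infty$ of these pieces. The Gauss map of this configuration has degree $k_1+k_2+2\ell-3\ell=1-g$, as the Gauss--Bonnet theorem requires.
\end{remark}

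\section{Final remarks}

The construction leaves several questions open.
\begin{enumerate}
\item Are there real analytic Bonnet pairs in every genus $g\ge2$? By passing to coverings, one example of genus two would suffice. The values $(m_1,m_2)=(2,3)$ and $(2,4)$ formally give genus two in~\eqref{eq:genus}, but reaching them would require control of our solutions far from $t=0$.
\item We used the reflection $\rho$ to reduce the period conditions to the single equation $x_1'(\mu)=0$. Are there real analytic pairs of higher genus whose images are not congruent, as there are in genus one~\cite{BHSF}?
\item Our cmc surfaces lie in de Sitter space, and only half of their flux is required to vanish. We do not answer the question of~\cite{HPSFS,HSFS}, whether a closed cmc surface of positive genus in $\R^3$ can have vanishing force and torque. Nor do we decide whether a compact Bonnet pair can have constant mean curvature.
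\end{enumerate}

\end{document}
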